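\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\hC}{\hat{\mathcal C}}
\newcommand{\tC}{\tilde{\mathcal C}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\vt}{\vartheta}
\newcommand{\eL}{\varepsilon_L}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

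\title{Exact WKB Analysis on Closed Riemann Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop exact WKB analysis for the Schr\"odinger equation with a holomorphic potential on a closed Riemann surface. For every nonzero holomorphic quadratic differential, we prove that the Voros symbols are Borel summable in a given direction if and only if this direction is not approximated superexponentially well by saddle connections. Thus they are summable in almost every direction, but the absence of saddle connections is not sufficient. When the zeros are simple, the Borel sums are Darboux coordinates for the Goldman form and determine the monodromy by a convergent product. As applications, we obtain exact Bohr--Sommerfeld conditions for real monodromy and sum the WKB expansion of the Yang--Yang function.
\end{abstract}

\noindent\emph{2020 Mathematics Subject Classification:} 34M60; 34E20; 30F30; 53D30

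\section{Introduction}

The exact WKB method expresses the monodromy of a Schr\"odinger equation through Borel sums of divergent period integrals, the Voros symbols \cite{Voros,DDP,KT}. Its basic theorem concerns a quadratic differential with simple zeros and with poles of order at least two. In a direction without saddle connections the Voros symbols are Borel summable, and their sums are the shear coordinates of the monodromy \cite{GMN,IN,All}. The summability statement goes back to \cite{DLS} and to unpublished work of Koike and Sch\"afke; see also \cite{Nemes,Nik1,Nik2}. On this basis Bertola and Korotkin \cite{BK} and Klimov \cite{Klimov} computed the first terms of the WKB expansion of the generating function of the monodromy map, a version of the Yang--Yang function of \cite{NRS}.

The poles are essential to this theory. They attract the trajectories, so that the surface splits into finitely many Stokes regions. The symplectic study of the monodromy map, however, began with holomorphic potentials on closed surfaces \cite{Kawai,BKN}. There the directions of saddle connections are dense \cite{Masur}, and in every other direction all trajectories are dense \cite{Strebel}. The leading exponential growth of the monodromy was studied in this setting by Dumas \cite{Dumas}. Suitable coordinates on the character variety were constructed by Bonahon \cite{Bonahon} and Fenyes \cite{Fenyes}; see also \cite{BKP}. As far as we know, it has remained open whether the WKB series can be summed here, and whether it determines the monodromy. We answer both questions.

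Let $\cC$ be a closed Riemann surface of genus $g\ge2$ with a holomorphic projective connection $S$ and a holomorphic quadratic differential $Q\ne0$. We study the equation
\begin{equation}\label{schr}
\partial^2\phi+\Big(\frac12S-\frac{Q}{\hbar^2}\Big)\phi=0 .
\end{equation}
After a choice of spin structure, its solutions form an ${\rm SL}(2,\CC)$ local system $E$. Let $\pi\colon\hC\to\cC$ be the normalization of the double cover $v^2=Q$, with involution $\mu$, and let $\hC^\times$ be the complement of the preimages of the zeros. Put $u=1/\hbar$. In the flat coordinate $z=\int v$, the function $\varphi=\phi\sqrt v$ satisfies
\begin{equation}\label{flat}
\varphi''=(u^2-q)\varphi,\qquad q=\frac{S-S_v}{2v^2},
\end{equation}
where $S_v$ is the Schwarzian derivative of $z$. The Riccati equation $s'+s^2=u^2-q$ has two formal solutions $s^\pm=\pm u+O(u^{-1})$. The Voros symbol of $\gamma\in H_1(\hC^\times,\Z)$ is the formal series
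\[
V_\gamma=\oint_\gamma s_{\rm odd}\,v=\sum_{j\ge0}V_j(\gamma)\,\hbar^{2j-1},\qquad s_{\rm odd}=\tfrac12(s^+-s^-).
\]

The Borel transform of a formal Laurent series $f=\sum f_k\hbar^k$ is $\hat f(\xi)=\sum_{k\ge1}f_k\xi^{k-1}/(k-1)!$. We call $f$ \emph{Borel summable in the direction} $\vt$ if $\hat f$ converges near $0$, continues analytically along the ray $e^{i\vt}\R_+$, and grows at most exponentially on this ray. The Borel sum is then
\[
\sum_{k\le0}f_k\hbar^k+\int_0^{e^{i\vt}\infty}e^{-\xi/\hbar}\hat f(\xi)\,d\xi ,
\]
for $\re(e^{i\vt}/\hbar)$ large enough.

A \emph{straight segment} is a geodesic of the metric $|Q|$ with no zero in its interior. An oriented straight segment on $\hC$ has \emph{direction} $\vt$ if $e^{-i\vt}v>0$ along it. A saddle connection is a straight segment on $\cC$ whose ends are zeros. Let $\cS$ be the set of saddle connections $\sigma$, each taken with either of its two directions $\vt_\sigma\in\R/2\pi\Z$. Let $\gamma_\sigma$ be the sum of the two lifts of $\sigma$, both oriented in the direction $\vt_\sigma$, and put $Z_\sigma=\int_{\gamma_\sigma}v$. For $x\in\hC^\times$, let $\cS_x$ be the set of straight segments $\sigma$ from $x$ to a zero, and put $Z_\sigma=2\int_\sigma v$. In both cases $|Z_\sigma|$ is twice the length of $\sigma$, and $\arg Z_\sigma=\vt_\sigma$ is its direction.

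\begin{Definition}
A direction $\vt$ is \emph{Diophantine} for $\cS$ (or for $\cS_x$) if there is a constant $N$ such that
\begin{equation}\label{dioph}
|\vt-\vt_\sigma|\ge e^{-N|Z_\sigma|}
\end{equation}
for all $\sigma$ in this set. It is \emph{saddle-free} if $\vt\neq\vt_\sigma$ for all $\sigma\in\cS$.
\end{Definition}

Our main result determines exactly when the Voros symbols are summable. It needs no genericity assumption, and the zeros of $Q$ may have any multiplicities.

\begin{Theorem}\label{T1}
The Borel transforms of the Voros symbols extend holomorphically to the domain $\CC\setminus\bigcup_{\sigma\in\cS}[1,\infty)Z_\sigma$. The Voros symbols are all Borel summable in the direction $\vt$ if and only if $\vt$ is Diophantine for $\cS$. The remaining directions form a dense $G_\delta$ set of Hausdorff dimension zero.
\end{Theorem}

In particular, for every $Q$ summability fails in uncountably many saddle-free directions. There is a parallel statement for the WKB solutions. It suffices to treat $s^-$, since $s^+(x)=-s^-(\mu x)$.

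\begin{Theorem}\label{T2}
Let $x\in\hC^\times$. The series $\hbar s^-(x)$ is Borel summable in the direction $\vt$ if and only if $\vt$ is Diophantine for $\cS_x$. Its sum is then $\hbar\varphi'(x)/\varphi(x)$, where $\varphi$ is a nonzero solution of \eqref{flat} that decays along the ray leaving $x$ in the direction $\vt$. For each $\vt$, the condition holds for almost every $x$.
\end{Theorem}

For a saddle-free $\vt$ the condition fails on a dense set of points $x$, so there are no Stokes regions. The Borel sums nevertheless give the monodromy. Put
\[
\HH_\vt=\{u:\re(e^{i\vt}u)>\kappa_0\},
\]
where $\kappa_0$ is a large constant depending only on $(\cC,S,Q)$. We write $\langle\cdot,\cdot\rangle$ for the cup product on $H^1(\hC,\CC)$. We write $\Omega_G$ for the Goldman form \cite{Goldman}, that is, the cup product on $H^1(\cC,{\rm End}_0E)$ combined with the trace.

\begin{Theorem}\label{T3}
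Let $\vt$ be saddle-free and let $1/\hbar\in\HH_\vt$.
\begin{enumerate}
\item The solutions that decay along rays of direction $\vt$ define a flat line bundle $\cA$ on $\hC^\times$. Its holonomy along $\gamma$ is $\pm\exp(-\rho^\vt_\gamma)$, where the sign is the monodromy of $\sqrt v$, and $\rho_\gamma^\vt$ is holomorphic in $\hbar$ and asymptotic to $V_\gamma$. If $\vt$ is Diophantine for $\cS$, then $\rho^\vt_\gamma$ is the Borel sum of $V_\gamma$.
\item Suppose that the zeros of $Q$ are simple. Then $\rho=\rho^\vt$ lies in the odd part of $H^1(\hC,\CC)$. The monodromy of \eqref{schr} is recovered from $\rho$ by the convergent product \eqref{product}. Moreover, $\rho$ extends to a system of local coordinates on the character variety, and $\Omega_G(t,t')=\langle\delta_t\rho,\delta_{t'}\rho\rangle$ for all tangent vectors $t,t'$.
\end{enumerate}
\end{Theorem}

Here $\delta$ denotes variation with respect to moduli. In a basis of odd cycles with $a_j^-\circ b_k^-=\frac12\delta_{jk}$, the last formula reads $\Omega_G=\sum2\,\delta\rho_{a_j^-}\wedge\delta\rho_{b_j^-}$. So the $\rho_\gamma$ play the role of the homological shear coordinates of \cite{BK,Klimov}.

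We give two applications. Equations with real monodromy are expected to describe the spectrum of the quantum Hitchin system \cite{Teschner,EFK}. They are singled out by an exact Bohr--Sommerfeld rule.

\begin{Corollary}\label{C1}
Let the zeros of $Q$ be simple, let $\vt$ be saddle-free and let $1/\hbar\in\HH_\vt$. The monodromy of \eqref{schr} is conjugate into ${\rm SL}(2,\R)$ if and only if $\im\rho^\vt_\gamma\in\pi\Z$ for all $\gamma\in H_1(\hC,\Z)$.
\end{Corollary}

Next, take $S$ to be the Bergman projective connection. Let $\mathcal F$ be the monodromy map, for $\hbar=1$, on the moduli space of pairs $(\cC,Q)$ with simple zeros and a Torelli marking. By \cite{BKN}, $\mathcal F^*\Omega_G(t,t')=\langle\delta_t[v],\delta_{t'}[v]\rangle$. Theorem~\ref{T3} therefore allows us to define the Yang--Yang function of a closed surface by the formula used in \cite{BK,Klimov} for surfaces with poles:
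\begin{equation}\label{YY}
\delta\mathcal G_B=-\tfrac12\mathcal F^*\langle\rho,\delta\rho\rangle+\tfrac12\langle[v],\delta[v]\rangle .
\end{equation}
The foliation defining $\rho$ is kept fixed in this formula.

\begin{Corollary}\label{C2}
Let the zeros of $Q$ be simple and let $\vt$ be Diophantine for $\cS$. For small $\hbar$ with $\arg\hbar=\vt$, and up to a constant independent of $\hbar$, the function $\mathcal G_B(\cC,Q/\hbar^2)-\frac{5\pi i}{3}(g-1)\log\hbar$ is the Borel sum of
\[
\sum_{k\ge1}G_{2k}\hbar^{2k},\qquad G_{2k}=-\frac1{2k}\sum_{j=1}^{k+1}j\,\langle V_{k+1-j},V_j\rangle .
\]
\end{Corollary}

Several ingredients come from earlier work. The bundle $\cA$ is an abelianization in the sense of \cite{GMN2,HN}. Its construction for dense trajectories is due to Fenyes \cite{Fenyes}, and we redo it in a form that lets the direction vary. On Teichm\"uller space, the Darboux property of shear coordinates is a theorem of S\"ozen and Bonahon \cite{SB}. The passage from Stokes jumps to Borel transforms extends the Ramis--Sibuya argument \cite{LR} to a dense set of rays, in the spirit of \cite{GMN,KS}. Summability along almost every ray in the presence of dense Stokes rays was found for certain explicit series by Bridgeland and Tulli \cite{BT}. The new steps are an estimate on the whole half-plane $\HH_\vt$ that is uniform over all trajectories, an exact formula for the dependence of $\rho^\vt$ on $\vt$, and a proof that the small divisors in the Borel plane cannot cancel.

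Section~\ref{S2} contains the estimates along trajectories. In Section~\ref{S3} we construct the coordinates $\rho^\vt$ and relate them to the monodromy. In Section~\ref{S4} we prove the summability criterion and deduce the results stated above.

\section{Holomorphic quadratic differentials and decaying solutions}\label{S2}

\subsection{Flat geometry}

The metric $|Q|$ is flat, with cone angle $(m+2)\pi$ at a zero of order $m$. Hence any two points of the universal cover $\tC$ are joined by a unique geodesic. We lift all local constructions to $\tC$, where $E$ is a fixed two-dimensional vector space.

Equation \eqref{schr} is unchanged when $v$ and $\hbar$ are multiplied by the same positive number. We use this to arrange that the zeros in $\tC$ are at least $100$ apart. Since $\cC$ is compact, there is $\alpha>0$ such that a ball of radius $L$ in $\tC$ contains $O(e^{\alpha L})$ zeros. For both $\cS$ and $\cS_x$ it follows that
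\begin{equation}\label{count}
\#\{\sigma:|Z_\sigma|\le L\}=O(e^{\alpha L}).
\end{equation}

\begin{Remark}\label{develop}
Suppose that a zero $p\in\tC$ is joined to two points of a straight segment by straight segments transversal to it. By the Gauss--Bonnet formula, the resulting triangle has no zero inside, so it is Euclidean. Thus $p$ has a well-defined position in the plane into which the segment is developed.
\end{Remark}

A straight ray that hits a zero has a \emph{left continuation}, which makes the angle $\pi$ on its left at every zero it meets. This is the limit of the parallel rays on its left. The right continuation is defined in the same way. From now on, rays and lines are infinite and are continued in one of these two ways when necessary. On a ray of direction $\vt$ we always use the branch of $v$ with $e^{-i\vt}v>0$.

Call a point \emph{clear} if its distance from the zeros is at least $10$. A \emph{step} is a segment of a line with clear endpoints and with length between $1$ and $30$. On a line, the points that are not clear form intervals of length at most $20$, which are at least $80$ apart. So any segment of length at least $1$ with clear endpoints can be divided into steps.

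\subsection{Transfer matrices}

Put $y=(y_-,y_+)$, where $y_\pm=\frac12(\varphi\pm\varphi'/u)$. Equation \eqref{flat} becomes
\begin{equation}\label{system}
y_\pm'=\pm uy_\pm\mp\frac q{2u}(y_-+y_+).
\end{equation}
We normalize the Wronskian as $y\wedge\tilde y=y_-\tilde y_+-y_+\tilde y_-$. Given a direction $\vt$, we write $\kappa=\re(e^{i\vt}u)$.

\begin{Lemma}\label{transfer}
There is $\beta\in(0,1)$ such that, for every step from $x$ to $x'$ of direction $\vt$ and for large $\kappa$,
\begin{equation}\label{M}
y(x)=e^{u\int_x^{x'}v}M\,y(x'),\qquad M=\diag(1,0)+O(\kappa^{-\beta}),\qquad \det M=e^{-2u\int_x^{x'}v}.
\end{equation}
The estimate is uniform in the step, in $\vt$ and in $\im(e^{i\vt}u)$.
\end{Lemma}

\begin{proof}
Rotating $z$ and $u$, we may take $\vt=0$. The formula for $\det M$ expresses the constancy of the Wronskian.

Consider any system $\eta'=(\diag(-u,u)+B)\eta$ on a horizontal segment of length $\ell$, with $\int\|B\|\le1$. For $B=0$ the backward propagator of $e^{uz}\eta$ has norm at most $1$. By Gronwall's inequality, the backward propagator for general $B$ is
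\begin{equation}\label{gronwall}
\diag(1,e^{-2u\ell})+O\Big(\int\|B\|\Big).
\end{equation}
If the step stays at distance at least $1$ from the zeros, then $q$ is bounded on it, and \eqref{gronwall} applied to \eqref{system} proves the lemma.

Otherwise the step passes within distance $1$ of a single zero, of order $m$. We compare with Bessel functions, following the method of \cite{Olver}. Centre $z$ at the zero and put $\nu=1/(m+2)$. Since $z^{2\nu}$ is a holomorphic coordinate on $\cC$,
\begin{equation}\label{qlocal}
q=\frac{1/4-\nu^2}{z^2}+q_1,\qquad q_1=O(|z|^{4\nu-2}).
\end{equation}
We treat the case $0\le\arg z\le\pi$. The case $-\pi\le\arg z\le0$ is its mirror image. At both endpoints $|\re z|\ge9$.

Let $\psi(t)=\sqrt{2t/\pi}\,K_\nu(t)$. For $|\arg t|\le\pi$ and $|t|\geq1$, both $e^t\psi$ and $-e^t\psi'$ equal $1+O(1/t)$. We also have the connection formula
\begin{equation}\label{connection}
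\psi(e^{i\pi}t)-\psi(e^{-i\pi}t)=2i\cos(\pi\nu)\,\psi(t).
\end{equation}
It shows that for $\pi\le|\arg t|\le3\pi/2$ and $|t|\geq 1$, both $e^t\psi$ and $-e^t\psi'$ equal $1+O(|t|^{-1}+e^{2\re t})$. Since $K_\nu(t)=O(|t|^{-\nu})$ near $0$, we obtain
\begin{equation}\label{psibound}
|e^t\psi(t)|\le C|t|^{1/2-\nu},\qquad|\arg t|\le3\pi/2 .
\end{equation}

The functions $\psi_-=\psi(uz)$ and $\psi_+=\psi(e^{-i\pi}uz)$ solve \eqref{flat} with $q_1$ omitted, and $\psi_-\wedge\psi_+=1$. Their arguments stay in the range of \eqref{psibound}. Write
\[
\varphi=c_-\psi_-+c_+\psi_+,\qquad\varphi'=c_-\psi_-'+c_+\psi_+',\qquad\eta_\pm=e^{\pm uz}c_\pm .
\]
Then $c_\pm'=\mp q_1\psi_\mp\varphi/(2u)$. So $\eta$ satisfies a system of the form above, with
\[
\|B\|\le C|u|^{-1}|z|^{4\nu-2}|uz|^{1-2\nu}=C|u|^{-2\nu}|z|^{2\nu-1}.
\]
Hence $\int\|B\|=O(\kappa^{-2\nu})$, however close the step comes to the zero. This includes steps through the zero. Indeed, the $c_\pm$ are Wronskians of solutions of two equations that are regular in the coordinate $z^{2\nu}$, so they are continuous there.

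It remains to compare $\eta$ with $y$ at the endpoints. For $t=uz$, the inequality $\arg t\ge\pi$ can hold only at the left endpoint and only if $\im u\ge0$. In that case $\re t=\kappa\re z-\im u\im z\le-9\kappa$. For $t=e^{-i\pi}uz$, the inequality $\arg t\le-\pi$ can hold only at the right endpoint and only if $\im u\le0$, and again $\re t\le-9\kappa$. Therefore $y=(1+O(\kappa^{-1}))\eta$ at both endpoints. The lemma follows, with $\beta$ the least value of $2\nu$.
\end{proof}

We fix $\kappa_0>10\alpha+10$ so large that, for $\kappa>\kappa_0$, the entries of $M-\diag(1,0)$ are smaller than $1/100$. We put $\eL=e^{-\kappa_0L/2}$, so that $e^{2\alpha L}\eL\to0$ exponentially as $L\to\infty$.

\subsection{Decaying solutions}

We describe a line of solutions by the ratio $w=y_+/y_-$. A pair $(x,\vt)$ with $x\in\hC^\times$ is \emph{forward $L$-singular} if the ray from $x$ in the direction $\vt$ hits a zero within distance $L$. It is \emph{backward $L$-singular} if the opposite ray does so. Both are closed conditions. We say $L$-\emph{singular} if either holds.

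\begin{Lemma}\label{decay}
Let $u\in\HH_\vt$.
\begin{enumerate}
\item The solutions that decay along a given ray of direction $\vt$ form a line $a\subset E$, which depends holomorphically on $u$. At the clear points of the ray it satisfies $|w|\le1/10$.
\item The line $a$ is continuous under locally uniform convergence of rays. If $(x,\vt)$ moves along a path of bounded length on which $u\in\HH_\vt$ and which contains no forward $L$-singular point, then $a$ varies by $O(\eL)$. The constant is locally uniform in $u$ and in $x\in\tC$, also near the zeros.
\end{enumerate}
\end{Lemma}

\begin{proof}
Backward transport along a step acts by $m(w)=(M_{21}+M_{22}w)/(M_{11}+M_{12}w)$. It maps the disc $|w|\le1$ into the disc $|w|\le1/10$, and
\begin{equation}\label{contract}
\frac{m(w_1)-m(w_2)}{w_1-w_2}=\frac{\det M}{(M_{11}+M_{12}w_1)(M_{11}+M_{12}w_2)} .
\end{equation}
So a step of length $\ell$ contracts the disc by a factor at most $e^{-\kappa\ell}$. Divide the ray into steps, starting from any clear point. The backward images of the discs are nested and shrink to a point, locally uniformly in $u$. By \eqref{M}, the corresponding solutions decay exponentially. No other solution decays, since the Wronskian is constant. This proves part~1.

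Suppose that two rays pass through clear points $x_1$ and $x_2$ that are very close to each other, on the same sheet, and at distance at least $L-30$ from the initial points. How close they must be depends only on $u$. Then the line $a$ of the second ray satisfies $|w|\le1$ at $x_1$. Contracting back along the first ray, we see that the two lines differ by $O(e^{-\kappa_0L})$. This gives continuity. A path as in the statement can be cut into $O(L)$ pieces such that the rays at the two ends of each piece are related in this way. Since $Le^{-\kappa_0L}=O(\eL)$, part~2 follows.
\end{proof}

\begin{Lemma}\label{jump}
Let $x$ be at distance at least $20$ from the zeros, and let $w$ describe the line $a$ of a ray from $x$ of direction $\vt$.
\begin{enumerate}
\item As $u\to\infty$ with $|\arg(e^{i\vt}u)|\le\pi/4$, the value $w(x)$ has the asymptotic expansion $w_{\rm f}(x)$ determined by $s^-=-u(1-w_{\rm f})/(1+w_{\rm f})$. The expansion is uniform in $x$.
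\item Suppose that the ray begins with a segment $\sigma\in\cS_x$ ending at a zero of order $m$. Then the values $w_l$, $w_r$ for its left and right continuations satisfy, on all of $\HH_\vt$,
\begin{equation}\label{wjump}
w_l-w_r=2i\cos\frac{\pi}{m+2}\,\exp\big(-uZ_\sigma+O(|Z_\sigma|\kappa^{-\beta})\big).
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{system}, $w'=2uw-\frac q{2u}(1+w)^2$, and $w_{\rm f}$ is the formal solution of this equation. Let $\Delta$ be the difference between $w$ and a long truncation of $w_{\rm f}$. On the first unit segment of the ray, $\Delta$ is bounded and satisfies $\Delta'=(2u+O(u^{-1}))\Delta+O(u^{-n})$. Integrating backward gives $\Delta(x)=O(e^{-\kappa}+|u|^{-n})$. This proves part~1.

For part~2 we use the notation of the proof of Lemma~\ref{transfer}. Consider the two steps of length $20$ that start at $z=-10$ and pass through the zero, on the left and on the right. By \eqref{M}, the line $a$ has $w=O(\kappa^{-\beta})$ at every clear point. So by \eqref{gronwall} the decaying solutions $\varphi_l$, $\varphi_r$ can be normalized so that $e^{uz}\eta=(1,0)+O(\kappa^{-\beta})$ along the respective steps. At the zero, both have $(c_-,c_+)=(1,0)+O(\kappa^{-\beta})$.

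On the common half of the two steps the functions $\psi_+$ coincide. By \eqref{connection}, the functions $\psi_-$ differ by $2i\cos(\pi\nu)\psi_+$. Evaluating the Wronskian at the zero, we find
\[
\varphi_r\wedge\varphi_l=2i\cos(\pi\nu)+O(\kappa^{-\beta}).
\]
At $z=-10$ the same Wronskian equals $e^{20u}(1+O(\kappa^{-\beta}))(w_l-w_r)$. Note that $2\cos(\pi\nu)\ge1$. We now go back to $x$ in at most $|Z_\sigma|$ steps. By \eqref{contract}, each of them multiplies $w_l-w_r$ by $\det M\,(1+O(\kappa^{-\beta}))$. This gives \eqref{wjump}, after increasing $\kappa_0$ if necessary.
\end{proof}

\section{Monodromy map}\label{S3}

\subsection{Homological shear coordinates}

Fix a saddle-free direction $\vt$ and $u\in\HH_\vt$. Then no point is both forward and backward singular. Call $x\in\hC^\times$ \emph{regular} if it is neither. At a regular point, let $a(x)$ and $b(x)=a(\mu x)$ be the lines of solutions that decay in the forward and in the backward direction. We call the pair $(a,b)$ the \emph{axis} of $x$.

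At a clear point the two lines are spanned by $(1,w)$ and $(\tilde w,1)$, with $|w|,|\tilde w|\le1/10$. The axis is constant along a trajectory, and every point is within distance $10$ of a clear point of its trajectory. Hence $a$ and $b$ are uniformly transversal on compact subsets of $\tC$.

We use the same letter for a line and for a vector spanning it. To an ordered pair of axes $(a,b)$, $(a',b')$ with $a'\ne b$ we attach the projection of $a$ to $a'$ along $b$:
\begin{equation}\label{proj}
a\longmapsto\frac{a\wedge b}{a'\wedge b}\,a'.
\end{equation}
Around a closed chain of axes, these maps compose to the identity if all the lines $a$ coincide, and also if all the lines $b$ coincide. Uniform transversality then gives the following property.
\begin{itemize}
\item[(P)] If, in a closed chain of $n$ axes, all the lines $a$ or all the lines $b$ agree up to $O(\eL)$, then the composition is $\exp O(n\eL)$.
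\end{itemize}

Let $\gamma$ be a polygonal path in $\hC^\times$ with regular vertices. By Remark~\ref{develop}, the $L$-singular points cut it into $O(e^{\alpha L})$ arcs. By Lemma~\ref{decay}, the axis is constant on each arc up to $O(\eL)$, and adjacent arcs share one of their two lines up to $O(\eL)$. Take the endpoints of $\gamma$ and a regular point in each arc, and let $T_L(\gamma)$ be the composition of the maps \eqref{proj} along this sequence.

A change of the chosen points, or the passage from $L$ to $L+1$, amounts to $O(e^{\alpha L})$ insertions and deletions of a point next to another point of the same arc. Each of these changes the composition by a factor $1+O(\eL)$. Therefore $T(\gamma)=\lim T_L(\gamma)$ exists, is nonzero and is holomorphic in $u$, and
\begin{equation}\label{approx}
T(\gamma)=T_L(\gamma)\big(1+O(e^{\alpha L}\eL)\big).
\end{equation}
This estimate is uniform for paths of bounded length with a bounded number of sides.

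The maps $T(\gamma)$ respect composition of paths. By (P), reversing a path inverts $T(\gamma)$. In a small rectangle without zeros the axis depends only on the transversal coordinate, so $T$ is trivial on every loop in the rectangle. Thus $T$ is the parallel transport of a flat line bundle $\cA$ on $\hC^\times$, whose fibre at a regular point $x$ is $a(x)$.

\begin{Proposition}\label{asym}
The holonomy of $\cA$ along $\gamma$, multiplied by the monodromy of $\sqrt v$, equals $\exp(-\rho_\gamma^\vt)$. Here $\rho^\vt_\gamma$ is holomorphic on $\HH_\vt$ and additive in $\gamma\in H_1(\hC^\times,\Z)$, and $\rho_\gamma^\vt\sim V_\gamma$ as $u\to\infty$ with $|\arg(e^{i\vt}u)|\le\pi/4$.
\end{Proposition}

\begin{proof}
Represent $\gamma$ by polygons at distance at least $20$ from the zeros. We compute $T_L(\gamma)$ in the variables $y$, which accounts for the monodromy of $\sqrt v$, and we use points tending to both ends of each arc. Along an arc the component $y_-$ evolves by \eqref{system}. At a backward singular point the map \eqref{proj} is the identity. At a forward singular point $w$ jumps from $w_{\rm in}$ to $w_{\rm out}$. Letting $L\to\infty$ with $u$ fixed, we see that we may take
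\begin{equation}\label{rho}
-\rho^\vt_\gamma=\oint_\gamma\Big({-u}+\frac q{2u}(1+w)\Big)v+\sum\log\frac{1-w_{\rm in}\tilde w}{1-w_{\rm out}\tilde w},
\end{equation}
where the sum runs over the forward singular points of $\gamma$.

By \eqref{wjump} and Remark~\ref{develop}, this sum is $O(e^{-\kappa})$. By Lemma~\ref{jump}, the expansion of the integral is obtained by substituting $w_{\rm f}$ for $w$. Formally,
\[
-u+\frac q{2u}(1+w_{\rm f})=s^--\big(\log(1+w_{\rm f})\big)',\qquad s^-=-s_{\rm odd}-\frac12\big(\log(\hbar s_{\rm odd})\big)'.
\]
Both logarithms are power series with single-valued coefficients, so $\rho_\gamma^\vt\sim V_\gamma$. Independence of the representative and additivity hold modulo $2\pi i$, and the expansion shows that they hold exactly.
\end{proof}

\subsection{Dependence on the direction}

Let $\sigma\in\cS$ and $u\in\HH_{\vt_\sigma}$, and orient $\sigma$. Let $a_l$, $a_r$ be the decaying lines of its forward continuations on the left and on the right. Let $b_l$, $b_r$ be those of its backward continuations on the same two sides. Define the cross-ratio
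\[
\cK_\sigma=\frac{(a_l\wedge b_r)(a_r\wedge b_l)}{(a_l\wedge b_l)(a_r\wedge b_r)}
=1+\frac{(w_l-w_r)(\tilde w_l-\tilde w_r)}{(1-w_l\tilde w_l)(1-w_r\tilde w_r)} .
\]
It does not depend on the orientation. Evaluate the last expression at the point of $\sigma$ at distance $20$ from one end, and apply \eqref{wjump} in both directions. Reversing the direction exchanges left and right, which gives a minus sign. If the ends of $\sigma$ are zeros of orders $m$ and $m'$, we obtain
\begin{equation}\label{K}
\log\cK_\sigma=4\cos\frac\pi{m+2}\cos\frac\pi{m'+2}\,\exp\big(-uZ_\sigma+O(|Z_\sigma|\kappa^{-\beta})\big)
\end{equation}
on $\HH_{\vt_\sigma}$. The coefficient is real and at least $1$. This positivity will be important in Section~\ref{S4}.

The class $\gamma_\sigma$ lies in the homology of $\hC$ relative to the zeros, which is dual to $H_1(\hC^\times)$ under the intersection pairing. Its norm is $O(|Z_\sigma|)$, as one sees by integrating closed forms that vanish near the zeros. The next statement takes the place of the formula of Delabaere, Dillinger and Pham \cite{DDP}.

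\begin{Proposition}\label{wall}
Let $\vt_1<\vt_2<\vt_1+\pi/4$ be saddle-free. On $\HH_{\vt_1}\cap\HH_{\vt_2}$ we have
\begin{equation}\label{wallformula}
\rho_\gamma^{\vt_2}-\rho_\gamma^{\vt_1}=\sum_{\vt_1<\vt_\sigma<\vt_2}(\gamma_\sigma\circ\gamma)\log\cK_\sigma .
\end{equation}
\end{Proposition}

\begin{proof}
A point $u$ of the intersection lies in $\HH_\vt$ for all $\vt\in[\vt_1,\vt_2]$. The series converges absolutely by \eqref{count} and \eqref{K}. We may take $\gamma$ to be a closed polygon whose sides are transversal to all these directions. We choose its vertices to be regular for $\vt_1$ and $\vt_2$ and to lie on no saddle connection. We will apply a discrete Stokes formula to the annulus $\gamma\times[\vt_1,\vt_2]$.

\emph{Cell decomposition.} Develop a side of $\gamma$ onto the vertical axis of the plane, with the rays pointing to the right. A ray is described by its initial height $r$ and its slope $k$, and $k$ increases with $\vt$. By Remark~\ref{develop}, the $L$-singular points lie on $O(e^{\alpha L})$ lines $r+t_pk=r_p$, where $(t_p,r_p)$ is the position of a zero. Here $t_p>0$ for forward singular points and $t_p<0$ for backward singular points.

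Cut the annulus along all these lines and above the vertices of $\gamma$. We obtain convex cells with $O(e^{2\alpha L})$ edges in total. In each cell the axis is constant up to $O(\eL)$. Choose a regular point in each cell.

For each vertex of the decomposition, compose the maps \eqref{proj} around the cells that contain it. At a vertex on the boundary of the annulus, close the chain by one extra link. Now multiply these numbers. Each interior edge is crossed twice, in opposite directions. A generic point of an edge is not singular in both senses, so by (P) the two crossings cancel up to $1+O(\eL)$. The extra links form two chains along the boundary. By \eqref{approx}, the product therefore tends to the ratio of the holonomies for $\vt_2$ and $\vt_1$ as $L\to\infty$.

\emph{Contributions of the vertices.} By (P), the vertices that are not both forward and backward $L$-singular contribute $\exp O(e^{2\alpha L}\eL)$ in total. The remaining vertices correspond to the crossings of $\gamma$ with the lifts of saddle connections $\sigma$ such that $\vt_1<\vt_\sigma<\vt_2$ and both ends of $\sigma$ are within distance $L$ of the crossing.

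Move such a vertex to $r=k=0$. As we approach it along the four coordinate half-axes, the axis tends to
\[
(a_l,b_l)\ \ (r>0),\qquad(a_l,b_r)\ \ (k>0),\qquad(a_r,b_r)\ \ (r<0),\qquad(a_r,b_l)\ \ (k<0).
\]
Near the vertex there are no forward $L$-singular points with $rk>0$ and no backward ones with $rk<0$. So (P) applies in each quadrant, and we may replace the chain by these four axes. The total error is again $\exp O(e^{2\alpha L}\eL)$.

Passing from $r<0$ to $r>0$ through $k>0$ sends $a_r$ to $\frac{a_r\wedge b_r}{a_l\wedge b_r}a_l$. Passing through $k<0$ sends it to $\frac{a_r\wedge b_l}{a_l\wedge b_l}a_l$. The ratio is $\cK_\sigma^{-1}$. The path $\gamma$ runs towards increasing $r$ exactly when the crossing contributes $+1$ to $\gamma_\sigma\circ\gamma$.

Letting $L\to\infty$ proves \eqref{wallformula} modulo $2\pi i$. Both sides tend to $0$ as $u\to\infty$ along $e^{-i\vt_1}\R_+$, so they are equal.
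\end{proof}

\subsection{Reconstruction of the monodromy}

In the rest of this section the zeros are simple and $\vt$ is saddle-free. The three separatrices leaving a zero have decaying lines $f_1$, $f_2$, $f_3$. These are distinct, because any two of the separatrices form a line. Along a shrinking loop around the branch point on $\hC$, the axes tend to
\[
(f_1,f_2),\ (f_1,f_3),\ (f_2,f_3),\ (f_2,f_1),\ (f_3,f_1),\ (f_3,f_2).
\]
By \eqref{approx}, the holonomy of $\cA$ along this loop is
\[
\frac{f_1\wedge f_3}{f_2\wedge f_3}\cdot\frac{f_2\wedge f_1}{f_3\wedge f_1}\cdot\frac{f_3\wedge f_2}{f_1\wedge f_2}=-1 .
\]
The monodromy of $\sqrt v$ along it is also $-1$.

At a regular point of $\cC$, the fibre of $\pi_*\cA$ is $a\oplus b=E$. Each link in the definition of $T_L$, taken on both sheets together, preserves the Wronskian up to $1+O(\eL)$. So the transport of $\pi_*\cA$ preserves it exactly. Thus, modulo $2\pi i$, $\rho^\vt$ vanishes on the small loops and on all cycles $\gamma+\mu\gamma$. By Proposition~\ref{asym} it vanishes on them exactly. Hence $\rho^\vt$ is an odd class in $H^1(\hC,\CC)$.

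Let $\gamma$ be a polygonal path on $\cC$ that avoids the zeros and has regular vertices. Let $x_1,\dots,x_n$ be its $L$-singular points, and let $P_0,\dots,P_n$ be the transports of $\pi_*\cA$ along the arcs into which they divide it. Each $x_j$ lies on a separatrix. Define a nilpotent endomorphism $D_j$ of the fibre of $\pi_*\cA$ at $x_j$ as follows. On the sheet where the separatrix is directed towards its zero, $D_j$ is the transport of $\cA$ along a detour. The detour runs to the zero on the side from which $\gamma$ arrives, goes once around the zero, and returns. On the other sheet $D_j=0$. The maps $P_j$ and $D_j$ depend only on the flat bundle $\cA$, and hence, up to isomorphism, only on $\rho^\vt$.

\begin{Proposition}\label{recon}
The parallel transport of $E$ along $\gamma$ equals
\begin{equation}\label{product}
\lim_{L\to\infty}P_n(1+D_n)\cdots P_1(1+D_1)P_0 .
\end{equation}
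\end{Proposition}

\begin{proof}
Trivialize $E$ along $\gamma$ by flat sections. We must show that the limit is the identity. At $x_j$ the axis on the first sheet jumps from $(a_{\rm in},b)$ to $(a_{\rm out},b)$, and these are the three lines of the zero. Identify the fibre of $\pi_*\cA$ at $x_j$ with $a_{\rm in}\oplus b$ by approaching $x_j$ along $\gamma$.

Along the detour the axes are $(a_{\rm in},b)$, $(a_{\rm in},a_{\rm out})$, $(b,a_{\rm out})$, $(b,a_{\rm in})$. So $D_j$ kills $b$ and projects $a_{\rm in}$ to $b$ along $a_{\rm out}$. Consequently $1-D_j$ is the identity on $b$ and projects $a_{\rm in}$ to $a_{\rm out}$ along $b$. This is exactly the map \eqref{proj} across $x_j$, taken on both sheets. By \eqref{approx}, $P_0$ and all $P_j(1+D_j)$ are $1+O(e^{\alpha L}\eL)$. Since $n=O(e^{\alpha L})$, the product tends to $1$.
\end{proof}

\subsection{Goldman symplectic form}

\begin{Proposition}\label{darboux}
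The class $\rho=\rho^\vt$ extends holomorphically to a neighbourhood of the monodromy in the character variety, and there $\Omega_G(t,t')=\langle\delta_t\rho,\delta_{t'}\rho\rangle$. In particular, $\rho$ is a system of local coordinates.
\end{Proposition}

\begin{proof}
Fix $u$. The monodromy of a projective structure is irreducible, so it is a smooth point of the character variety. Realize a small polydisc around it by a holomorphic family of flat ${\rm SL}(2,\CC)$ connections on the underlying bundle. Steps have bounded length, so the entries of $M-\diag(1,0)$ remain smaller than $1/50$, and $\det M$ does not change. Nothing else was used in Lemma~\ref{decay} or in the construction of $\cA$. Thus $\rho$ extends holomorphically, and all estimates are uniform on the polydisc. By Cauchy's inequalities they also hold for derivatives.

\emph{Two cocycles.} Tile $\cC$ by finitely many small rectangles with sides parallel and perpendicular to the direction $\vt$, such that the zeros are corners. Cut each rectangle along every trajectory segment that contains an $L$-singular point. This gives $O(e^{\alpha L})$ tiles. In each tile $i$, choose a regular point and a flat frame $F_i=(a_i,b_i)$ spanning its axis, with $a_i\wedge b_i=1$. We take the frames to be holomorphic and uniformly bounded on the polydisc. This is achieved by normalizing $a_i$ by $y_-=1$ at a nearby clear point of the trajectory.

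At a zero we make a special choice. Normalize $f_1$, $f_2$, $f_3$ by $f_1\wedge f_2=f_2\wedge f_3=f_3\wedge f_1=1$, so that $f_1+f_2+f_3=0$. For the six tiles at this zero, take frames within $O(\eL)$ of frames of the form $(f_j,\pm f_k)$.

Consider the cell complex dual to the tiling. On it, the tangent vectors to the character variety are represented by the cocycle
\[
U_{ij}=\delta F_jF_j^{-1}-\delta F_iF_i^{-1}.
\]
On the lift of the complex to $\hC$, the chosen vectors trivialize $\cA$ at the vertices. Let $T_{ij}$ be the transport of $\cA$ along an edge. Then $\theta_{ij}=-\delta\log T_{ij}$ is a cocycle representing $\delta\rho$. Triangulate the faces and extend both cocycles to the diagonals. The two forms to be compared are
\[
\tfrac12\sum\tr(U_{ij}\wedge U_{jk})\qquad\text{and}\qquad\tfrac12\sum\theta_{ij}\wedge\theta_{jk},
\]
summed over the oriented triangles on $\cC$ and on $\hC$ respectively.

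\emph{Comparison on a face.} By \eqref{approx}, we may replace $T_{ij}$ by the map \eqref{proj}, at the cost of an error $O(e^{\alpha L}\eL)$. A face corresponds to a corner of the tiling and has at most six vertices.

Suppose that the corner is not a zero. Then it is not singular in both senses. So on one of the two sheets the lines $a_i$ agree up to $O(\eL)$, and with this error we may take them to be equal. Then every $U_{ij}$ is traceless and preserves the common line, with eigenvalue $\theta_{ij}$. On the other sheet the cocycle is $-\theta_{ij}$. Hence $\tr(U_{ij}\wedge U_{jk})=2\theta_{ij}\wedge\theta_{jk}$, which is the sum of the contributions of the two sheets.

Suppose that the corner is a zero. Up to the same errors, the frames are then related by constant matrices and $T_{ij}=\pm1$. So both cocycles vanish on this face.

The two forms therefore differ by $O(e^{2\alpha L}\eL)$ for every $L$, and so they are equal. Finally, $\Omega_G$ is nondegenerate, and both the character variety and the odd part of $H^1(\hC,\CC)$ have dimension $6g-6$. Hence $\rho$ is a local biholomorphism.
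\end{proof}

\section{Borel summation of the WKB expansion}\label{S4}

\subsection{A criterion for summability}

Let $(Z_\sigma)$ be a countable family of complex numbers that satisfies \eqref{count} and $|Z_\sigma|\ge2$, and put $\vt_\sigma=\arg Z_\sigma$. Let $f=\sum_{k\ge1}f_ku^{-k}$ be a formal series. Suppose that we are given holomorphic functions $J_\sigma$ on $\HH_{\vt_\sigma}$, and holomorphic functions $f^\vt$ on $\HH_\vt$ for all $\vt\notin\{\vt_\sigma\}$. We consider the following conditions.
\begin{itemize}
\item[(a)] $f^\vt\sim f$ as $u\to\infty$ with $|\arg(e^{i\vt}u)|\le\pi/4$.
\item[(b)] $f^{\vt_2}-f^{\vt_1}=\sum_{\vt_1<\vt_\sigma<\vt_2}J_\sigma$ whenever $0<\vt_2-\vt_1<\pi/4$.
\item[(c)] $J_\sigma=\lambda_\sigma\exp(-uZ_\sigma+O(|Z_\sigma|\kappa^{-\beta}))$, where $\kappa=\re(e^{i\vt_\sigma}u)$ and $\lambda_\sigma=O(|Z_\sigma|)$.
\item[(d)] $|\lambda_\sigma|\ge1$, and $\lambda_\sigma/|\lambda_\sigma|$ is the value at $\vt_\sigma$ of a continuous function on the circle.
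\item[(e)] For some $d$, the $Z_\sigma$ are the values of a homomorphism $\Z^d\to\CC$ on vectors of norm $O(|Z_\sigma|)$.
\end{itemize}

\begin{Proposition}\label{suff}
Assume {\rm (a)--(c)}. Then $\hat f$ extends holomorphically to $\CC\setminus\bigcup[1,\infty)Z_\sigma$. If $\vt$ satisfies \eqref{dioph}, then $f$ is Borel summable in the direction $\vt$, and its sum is $f^\vt$. In this case every derivative of $\hat f$ also grows at most exponentially on the ray.
\end{Proposition}

\begin{proof}
Take a large $R$ and put $u_\sigma=Re^{-i\vt_\sigma}$. For $\vt\notin\{\vt_\sigma\}$, consider the contour
\[
\ell^\vt_\sigma=u_\sigma+e^{-i\vt_\sigma\pm i\pi/4}\,\R_+,
\]
where the sign is that of $\vt-\vt_\sigma\in(-\pi,\pi]$. It stays at distance at least $|u|/4$ from every point $u$ of the sector $W_\vt=\{|u|>10R,\ |\arg(e^{i\vt}u)|<\pi/8\}$. On this sector put
\[
I_\sigma^\vt(u)=\frac1{2\pi i}\int_{\ell_\sigma^\vt}\frac{J_\sigma(u')}{u-u'}\,du'.
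\]
By (c) and \eqref{count}, the sums $\sum_\sigma\int|J_\sigma(u')|\,|u'|^k|du'|$ are finite. So $\sum I_\sigma^\vt$ converges and may be expanded asymptotically term by term.

On $W_{\vt_1}\cap W_{\vt_2}$, the residue theorem shows that $I_\sigma^{\vt_2}-I_\sigma^{\vt_1}$ equals $J_\sigma$ if $\vt_1<\vt_\sigma<\vt_2$, and $0$ otherwise. By (b), the functions $f^\vt-\sum I^\vt_\sigma$ glue to a holomorphic function $F$ on $|u|>10R$. By (a), $F$ vanishes at infinity. Hence $\hat F$ is entire of exponential type, and its Laplace transform is $F$. Comparing expansions, we find that near $\xi=0$
\begin{equation}\label{borel}
\hat f(\xi)=\hat F(\xi)+\sum_\sigma B_\sigma(\xi),\qquad B_\sigma(\xi)=\frac1{2\pi i}\int_{u_\sigma}^\infty J_\sigma(u)e^{u\xi}\,du .
\end{equation}

Condition (c) holds on a whole half-plane. We may therefore integrate along $u_\sigma+\omega\R_+$ for any unit vector $\omega$ with $\re(\omega Z_\sigma)>0$. The integral converges when $\re(\omega(Z_\sigma-\xi))>0$. For $\xi$ off the cut $[1,\infty)Z_\sigma$, the supremum of $\re(\omega(Z_\sigma-\xi))$ over such $\omega$ is the distance from $\xi$ to the cut. So $B_\sigma$ is holomorphic off the cut, and
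\begin{equation}\label{Bbound}
|B_\sigma(\xi)|\le\frac{C\,e^{R|\xi|-(R-C)|Z_\sigma|}}{\dist(\xi,[1,\infty)Z_\sigma)},
\end{equation}
with $C$ independent of $R$ and $\sigma$. This proves the first assertion.

Suppose that \eqref{dioph} holds. On the ray $e^{i\vt}\R_+$ the denominator in \eqref{Bbound} is then at least a constant multiple of $e^{-N|Z_\sigma|}$. Choose $R>C+N+\alpha$. Then $\sum|B_\sigma(\xi)|=O(e^{R|\xi|})$ on the ray, so $f$ is summable. Cauchy's inequalities for the individual $B_\sigma$, with a larger $R$, give the bounds for the derivatives.

The Laplace transform can now be taken term by term. Let $u\in e^{-i\vt}\R_+$ be large. If necessary, turn $\ell_\sigma^\vt$ further in the same sense, until $\re(e^{i\vt}u')\le R$ on it. The total turning angle stays below $\pi/2$, and the contour does not cross $u$. Fubini's theorem then shows that the Laplace transform of $B_\sigma$ is $I_\sigma^\vt(u)$. Hence the Borel sum is $F+\sum I_\sigma^\vt=f^\vt$.
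\end{proof}

\begin{Proposition}\label{nec}
Assume {\rm (a)--(e)}. If \eqref{dioph} holds for no $N$, then $f$ is not Borel summable in the direction $\vt$.
\end{Proposition}

\begin{proof}
We may take $\vt=0$. Fix $R$ in \eqref{borel}, and let $N$ be large. The constants below do not depend on $N$. By assumption there is $\sigma_0$ with $\re Z_{\sigma_0}>0$ and
\[
|\im Z_{\sigma_0}|\le e^{-(2d+1)NL},\qquad L=|Z_{\sigma_0}|\ge2 .
\]

\emph{A gap among the small divisors.} We claim that one of the $d+1$ intervals
\[
\big(e^{-(2j+1)NL},\,e^{-2jNL}\big),\qquad j=0,\dots,d,
\]
contains no number $|\im Z_\sigma|$ with $|Z_\sigma|\le L+1$. Otherwise choose such a $\sigma$ for each interval. By (e) and Cramer's rule, the corresponding $d+1$ vectors of $\Z^d$ satisfy a nontrivial integer relation with coefficients $O(L^d)$. The same relation holds for the numbers $\im Z_\sigma$. But consecutive intervals are separated by the factor $e^{NL}$. For large $N$, the first nonzero term of the relation therefore exceeds the sum of the others in modulus. This is a contradiction.

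Let $(\epsilon,e^{NL}\epsilon)$ be an empty interval, so that $\epsilon\le e^{-NL}$. Call $\sigma$ \emph{near} if $|Z_\sigma|\le L+1$, $\re Z_\sigma>0$ and $|\im Z_\sigma|\le\epsilon$. Then $\sigma_0$ is near. The cut of any $\sigma$ that is not near lies at distance at least $e^{NL}\epsilon$ from $[0,L]$. Put
\[
\xi=\min_{\sigma\ {\rm near}}\re Z_\sigma-4\epsilon\in[1,L].
\]
The segment $[0,\xi]$ meets no cut, so \eqref{borel} gives the continuation of $\hat f$ along it.

\emph{The size of $\hat f(\xi)$.} By \eqref{Bbound}, the function $\hat F$ and the terms that are not near contribute $O(e^{CL}e^{-NL}\epsilon^{-1})$ in total. For a near $\sigma$ we integrate along $u=u_\sigma+t$, $t>0$. By (c),
\[
\big|J_\sigma(u)-\lambda_\sigma e^{-uZ_\sigma}\big|\,|e^{u\xi}|\le e^{CL}t^{-\beta}e^{-4\epsilon t}.
\]
It follows that $2\pi iB_\sigma(\xi)=\lambda_\sigma/(Z_\sigma-\xi)+O(e^{CL}\epsilon^{\beta-1})$. Using \eqref{count} and increasing $C$, we obtain
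\[
2\pi i\hat f(\xi)=\sum_{\sigma\ {\rm near}}\frac{\lambda_\sigma}{Z_\sigma-\xi}+O\big(\epsilon^{-1}e^{(C-\beta N)L}\big).
\]

For a near $\sigma$ we have $|\arg(Z_\sigma-\xi)|<\pi/8$. By (d), for large $N$ all terms of the sum therefore lie in one sector of opening $\pi/2$. One of them has modulus at least $1/(5\epsilon)$. Hence
\[
|\hat f(\xi)|\ge\frac1{100\,\epsilon}\ge\frac{e^{N\xi}}{100}.
\]
Since $N$ is arbitrarily large and $\xi\ge1$, no exponential bound holds on the positive axis.
\end{proof}

\subsection{Voros symbols and WKB solutions}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T3}]
For $\gamma\in H_1(\hC^\times,\CC)$, take
\[
f=V_\gamma-u\oint_\gamma v,\qquad f^\vt=\rho^\vt_\gamma-u\oint_\gamma v,\qquad J_\sigma=(\gamma_\sigma\circ\gamma)\log\cK_\sigma .
\]
Conditions (a), (b) and (c) follow from Proposition~\ref{asym}, Proposition~\ref{wall} and \eqref{K}. Proposition~\ref{suff} gives the continuation of the Borel transform and the summability in Diophantine directions. It also identifies the Borel sum with $\rho_\gamma^\vt$. Together with the results of Section~\ref{S3}, this proves Theorem~\ref{T3}.

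For the converse, choose $\gamma$ to be dual to $v$, so that $\gamma'\circ\gamma=\int_{\gamma'}v$ for every relative cycle $\gamma'$. Then
\[
\lambda_\sigma=4\cos\frac\pi{m+2}\cos\frac\pi{m'+2}\,Z_\sigma ,
\]
so (d) holds. Condition (e) holds for the relative homology lattice. By Proposition~\ref{nec}, this linear combination of Voros symbols is not summable in any non-Diophantine direction.

The non-Diophantine directions form the set
\[
\bigcap_{N\ge1}\bigcup_{\sigma\in\cS}\big\{\vt:|\vt-\vt_\sigma|<e^{-N|Z_\sigma|}\big\}.
\]
It is a $G_\delta$ set, and it contains the directions $\vt_\sigma$, which are dense \cite{Masur}. For each $N$, every other point of this set lies in infinitely many of the intervals. By \eqref{count}, its Hausdorff dimension is at most $\alpha/N$ for every $N$, and so it is zero.
\end{proof}

\begin{Remark}
By \eqref{wallformula}, $\rho^\vt$ is continuous in $\vt$ on the set of saddle-free directions. So in a saddle-free direction where summability fails, $\rho^\vt$ is still the limit of the Borel sums in nearby Diophantine directions.
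\end{Remark}

\begin{proof}[Proof of Theorem \ref{T2}]
Rescale so that $x$ is at distance at least $20$ from the zeros. We use the family $\cS_x$ and take
\[
f=1+\hbar s^-(x),\qquad f^\vt=1+\hbar\frac{\varphi'(x)}{\varphi(x)}=\frac{2w}{1+w},\qquad J_\sigma=\frac{2(w_l-w_r)}{(1+w_l)(1+w_r)} .
\]
Lemma~\ref{jump} gives (a), (c) and (d), with $\lambda_\sigma=4i\cos\frac\pi{m+2}$. Condition (e) holds for the homology of $\hC$ relative to $x$ and the zeros.

To check (b), cut $[\vt_1,\vt_2]$ at the $O(e^{\alpha L})$ directions in which $x$ is forward $L$-singular. By Lemma~\ref{decay}, $f^\vt$ varies by $O(\eL)$ on each piece and jumps by $J_\sigma$ at $\vt_\sigma$. Letting $L\to\infty$ gives (b). The criterion and the value of the sum now follow from Propositions~\ref{suff} and~\ref{nec}.

Finally, fix $\vt$. Consider the points $x$ for which some $\sigma\in\cS_x$ satisfies $n\le|Z_\sigma|\le n+1$ and $|\vt-\vt_\sigma|<e^{-n}$. They lie in a bounded number of thin sectors centred at the zeros, of total area $O(n^2e^{-n})$. By the Borel--Cantelli lemma, almost every $x$ belongs to only finitely many of these sets. If such a point does not lie on a separatrix, then $\vt$ is Diophantine for $\cS_x$.
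\end{proof}

\subsection{Real monodromy and the Yang--Yang function}

\begin{proof}[Proof of Corollary \ref{C1}]
The condition says that the holonomy of $\cA$ is real. Suppose that $E$ has a flat real structure. Complex conjugation preserves decay, so all axes are real. Then the maps \eqref{proj} are real, and so is the holonomy of $\cA$.

Conversely, if the holonomy is real, then $\cA$ is the complexification of a flat real line bundle. All factors in \eqref{product} preserve the direct image of this real bundle. So the monodromy preserves a real form of the fibre of $E$. Since it has determinant $1$, it is conjugate into ${\rm SL}(2,\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
On the ray $\hbar\mapsto(\cC,Q/\hbar^2)$ the last term of \eqref{YY} vanishes. Hence
\[
\hbar\partial_\hbar\mathcal G_B=-\tfrac12\langle\rho,\hbar\partial_\hbar\rho\rangle .
\]
Consider the series whose Borel transforms are holomorphic in the star-shaped domain of Theorem~\ref{T1} and have all derivatives of exponential growth on the ray. This class is stable under products, under division by $\hbar$, under $\hbar\partial_\hbar$, and under the inverse of $\hbar\partial_\hbar$ on series in positive powers. Borel summation commutes with these operations. By Proposition~\ref{suff}, the Voros symbols belong to this class. Using the skew-symmetry of the pairing, we conclude that $\hbar\partial_\hbar\mathcal G_B$ is the Borel sum of
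\[
-\frac12\sum_{i,j\geq0}(2j-1)\langle V_i,V_j\rangle\hbar^{2i+2j-2}=-\sum_{k\ge0}\hbar^{2k}\sum_{j=1}^{k+1}j\,\langle V_{k+1-j},V_j\rangle .
\]
It remains to compute the constant term and to integrate. We have $V_0=[v]$ and $V_1=[-qv/2]$. By \eqref{qlocal}, the form $-zqv/2$ has residue $-5/24$ at each of the $4g-4$ branch points. The Riemann bilinear relation then gives $-\langle V_0,V_1\rangle=\frac{5\pi i}3(g-1)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{All} Allegretti D.G.L., Voros symbols as cluster coordinates, \emph{J. Topol.} \textbf{12} (2019), 1031--1068.

\bibitem{BK} Bertola M., Korotkin D., WKB expansion for a Yang--Yang generating function and the Bergman tau function, \emph{Theoret. and Math. Phys.} \textbf{206} (2021), 258--295, arXiv:1910.07140.

\bibitem{BKN} Bertola M., Korotkin D., Norton C., Symplectic geometry of the moduli space of projective structures in homological coordinates, \emph{Invent. Math.} \textbf{210} (2017), 759--814.

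\bibitem{BKP} Bertola M., Korotkin D., Pillet J., New systems of log-canonical coordinates on ${\rm SL}(2,\CC)$ character varieties of compact Riemann surfaces, arXiv:2505.06830.

\bibitem{Bonahon} Bonahon F., Shearing hyperbolic surfaces, bending pleated surfaces and Thurston's symplectic form, \emph{Ann. Fac. Sci. Toulouse Math.} \textbf{5} (1996), 233--297.

\bibitem{BT} Bridgeland T., Tulli I., Resurgence and Riemann--Hilbert problems for elliptic Calabi--Yau threefolds, preprint, 2024.

\bibitem{DDP} Delabaere E., Dillinger H., Pham F., R\'esurgence de Voros et p\'eriodes des courbes hyperelliptiques, \emph{Ann. Inst. Fourier} \textbf{43} (1993), 163--199.

\bibitem{Dumas} Dumas D., Holonomy limits of complex projective structures, \emph{Adv. Math.} \textbf{315} (2017), 427--473.

\bibitem{DLS} Dunster T.M., Lutz D.A., Sch\"afke R., Convergent Liouville--Green expansions for second-order linear differential equations, with an application to Bessel functions, \emph{Proc. Roy. Soc. London Ser.~A} \textbf{440} (1993), 37--54.

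\bibitem{EFK} Etingof P., Frenkel E., Kazhdan D., Hecke operators and analytic Langlands correspondence for curves over local fields, \emph{Duke Math. J.} \textbf{172} (2023), 2015--2071.

\bibitem{Fenyes} Fenyes A., A dynamical perspective on shear-bend coordinates, arXiv:1510.05757.

\bibitem{GMN} Gaiotto D., Moore G.W., Neitzke A., Wall-crossing, Hitchin systems, and the WKB approximation, \emph{Adv. Math.} \textbf{234} (2013), 239--403, arXiv:0907.3987.

\bibitem{GMN2} Gaiotto D., Moore G.W., Neitzke A., Spectral networks, \emph{Ann. Henri Poincar\'e} \textbf{14} (2013), 1643--1731, arXiv:1204.4824.

\bibitem{Goldman} Goldman W.M., The symplectic nature of fundamental groups of surfaces, \emph{Adv. Math.} \textbf{54} (1984), 200--225.

\bibitem{HN} Hollands L., Neitzke A., Spectral networks and Fenchel--Nielsen coordinates, \emph{Lett. Math. Phys.} \textbf{106} (2016), 811--877, arXiv:1312.2979.

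\bibitem{IN} Iwaki K., Nakanishi T., Exact WKB analysis and cluster algebras, \emph{J. Phys. A} \textbf{47} (2014), 474009.

\bibitem{Kawai} Kawai S., The symplectic nature of the space of projective connections on Riemann surfaces, \emph{Math. Ann.} \textbf{305} (1996), 161--182.

\bibitem{KT} Kawai T., Takei Y., \emph{Algebraic analysis of singular perturbation theory}, Amer. Math. Soc., Providence, RI, 2005.

\bibitem{Klimov} Klimov R., On generalized WKB expansion of monodromy generating function, \emph{SIGMA} \textbf{19} (2023), 026, arXiv:2206.10578.

\bibitem{KS} Kontsevich M., Soibelman Y., Analyticity and resurgence in wall-crossing formulas, \emph{Lett. Math. Phys.} \textbf{112} (2022), 32.

\bibitem{LR} Loday-Richaud M., \emph{Divergent series, summability and resurgence II}, Springer, Cham, 2016.

\bibitem{Masur} Masur H., Closed trajectories for quadratic differentials with an application to billiards, \emph{Duke Math. J.} \textbf{53} (1986), 307--314.

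\bibitem{NRS} Nekrasov N., Rosly A., Shatashvili S., Darboux coordinates, Yang--Yang functional, and gauge theory, \emph{Nuclear Phys. B Proc. Suppl.} \textbf{216} (2011), 69--93.

\bibitem{Nemes} Nemes G., On the Borel summability of WKB solutions of certain Schr\"odinger-type differential equations, \emph{J. Approx. Theory} \textbf{265} (2021), 105562.

\bibitem{Nik1} Nikolaev N., Existence and uniqueness of exact WKB solutions for second-order singularly perturbed linear ODEs, \emph{Comm. Math. Phys.} \textbf{400} (2023), 463--517.

\bibitem{Nik2} Nikolaev N., Geometry and resurgence of WKB solutions of Schr\"odinger equations, preprint, 2024.

\bibitem{Olver} Olver F.W.J., \emph{Asymptotics and special functions}, Academic Press, New York, 1974.

\bibitem{SB} S\"ozen Y., Bonahon F., The Weil--Petersson and Thurston symplectic forms, \emph{Duke Math. J.} \textbf{108} (2001), 581--597.

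\bibitem{Strebel} Strebel K., \emph{Quadratic differentials}, Springer, Berlin, 1984.

\bibitem{Teschner} Teschner J., Quantisation conditions of the quantum Hitchin system and the real geometric Langlands correspondence, in \emph{Geometry and Physics, Vol.~I}, Oxford University Press, Oxford, 2018.

\bibitem{Voros} Voros A., The return of the quartic oscillator. The complex WKB method, \emph{Ann. Inst. H. Poincar\'e Sect.~A} \textbf{39} (1983), 211--338.

\end{thebibliography}

\end{document}
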